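\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RE{\mathbb R}\def\CO{\mathbb C}\def\ZE{\mathbb Z}
\def\sa{\mathsf a}\def\sbb{\mathsf b}\def\se{\mathsf e}
\def\ve{\varepsilon}\def\db{\bar\partial}\def\hO{\widehat\Omega}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Res{\operatorname{Res}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}
\title[Inverse Scattering from the phase shifts]{Inverse Scattering for planar obstacles from the phase shifts at a single frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Factorization Method recovers an obstacle from the eigenvalues and the eigenfunctions of the Far Field Operator at one frequency. We show that the eigenvalues alone determine, up to congruence, a smooth planar Dirichlet obstacle with at least four components, within the class of obstacles whose Green function has rationally independent periods. This explicit generic condition involves only the conformal type of the exterior; no symmetry, convexity or analyticity is required. The frequency is arbitrary outside the interior Dirichlet spectrum. As a consequence, such obstacles are also determined by their scattering phase.
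\end{abstract}
\maketitle

\section{Introduction}
In \cite{MP}, Mantile and Posilicano showed, for a wide class of self-adjoint boundary conditions, that an obstacle can be read off from the Scattering Matrix $S_k$ at a single frequency $k$. Their criterion extends that of Kirsch \cite{Ki}: it tests the convergence of a series built from the eigenvalues and the eigenfunctions of the Far Field Operator $F_k$. The eigenvalues, equivalently the phase shifts, form one sequence of numbers which rigid motions leave unchanged. They are the exterior counterpart of the frequencies of a drum, and one would like to know whether they determine the shape by themselves.

We give a positive answer for a large class of planar Dirichlet obstacles. Let $K\subset\RE^2$ be smooth, with $N$ components, and let $G$ be the Green function of its exterior with pole at infinity. We call $K$ \emph{non-degenerate} if $G$ is a Morse function. We call it \emph{non-resonant} if, in addition, the fluxes of $\nabla G$ through the boundary components and through arcs joining one critical point to the others are rationally independent (see Definition \ref{def}). Suppose that $K$ is non-resonant with $N\ge4$, that $K'$ is non-degenerate with at most $N$ components, and that $k^2$ is a Dirichlet eigenvalue of neither. We prove (see Theorem \ref{main}) that
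$$
\text{$F_k^{K}$ and $F_k^{K'}$ have the same eigenvalues}\iff\text{$K$ and $K'$ are congruent.}
$$
The bound on the number of components of $K'$ can be dropped if $K'$ is non-resonant too. Non-resonance is generic and depends only on the finitely many conformal moduli of the exterior. Each admissible conformal type is realized by an infinite-dimensional family of obstacles, and the theorem applies to all of them.

The proof has four steps.
\par\noindent$\bullet$ The small eigenvalues come in pairs $\lambda_M^\pm$. Their normalized product has a complete expansion in powers of $1/M$, with coefficients quasi-periodic in $M$. By non-resonance, the data determine each coefficient as a function on a torus (see Section \ref{direct}).
\par\noindent$\bullet$ The leading coefficient is built from theta functions. By Torelli's theorem it determines the exterior up to a conformal map $\psi$ (see Subsection \ref{conf}).
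\par\noindent$\bullet$ Translating the whole expansion by the complex periods has the effect of varying $G$ in a family of harmonic functions. This gives an identity for $\psi$ at the moving critical points (see Subsection \ref{move}).
\par\noindent$\bullet$ The monodromy of the critical points forces $\psi$ to be a rigid motion (see Subsection \ref{mono}).

Spectral uniqueness results for obstacles are few, and those known to us use all frequencies. Balls are determined by their resonances \cite{HZw}, \cite{Ch}, and isophasal classes of planar obstacles are compact \cite{HZe}. The closest result is due to Zelditch \cite{Z1}: a mirror-symmetric pair of convex analytic obstacles is determined, among such pairs, by its resonances or by its scattering phase. The inverse problem for the phase shifts is discussed in the survey \cite{Z2}, which reports that it had not been studied for general obstacles. For one analytic impedance obstacle, the leading asymptotics of the far field spectrum was found by Pelekanos and Leem \cite{PL}; it is governed by the capacity. Reduced data need not give uniqueness: Wu and Yang \cite{WY} construct obstacles with several components which share the far field of one plane wave.

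Several ideas come from other contexts. Quasi-periodic asymptotics on systems of curves go back to Widom \cite{Wi}. The third step is suggested by the role of filling fractions in multi-cut matrix models \cite{BG}. Solutions with a holomorphic Morse phase were introduced into inverse problems by Bukhgeim \cite{Bu}, and near the critical points we use an error function ansatz in the spirit of \cite{Bl}. Faber polynomials are combined with Vekua's operator also in \cite{PL}.

We do not settle the cases of fewer than four components, of resonant obstacles, or of higher dimensions.

\section{Notations and preliminaries.}
\subsection{Notations.}{\ }
\vskip3pt\noindent$\bullet$ $\RE^2\equiv\CO\ni z=re^{i\vartheta}$, $\partial=\partial_z$, $\db=\partial_{\bar z}$ and $\kappa=k^2/4$. The Helmholtz equation reads $\partial\db u+\kappa u=0$.
\vskip3pt\noindent$\bullet$ An \emph{obstacle} $K$ is a union of $N=n+1$ disjoint closed Jordan regions with $C^\infty$ boundaries $\Gamma_0,\dots,\Gamma_n$, oriented counterclockwise. We set $\Gamma=\partial K$, $\Omega=\CO\backslash K$ and $\hO=\Omega\cup\{\infty\}$.
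\vskip3pt\noindent$\bullet$ $\omega_j$ is the harmonic measure of $\Gamma_j$ in $\hO$, and $\varpi_j=\omega_j(\infty)$. We write $\omega=(\omega_1,\dots,\omega_n)$ and $\varpi=\omega(\infty)$.
\vskip3pt\noindent$\bullet$ $[u,u']_L=\int_L(u\,\partial_\nu u'-u'\partial_\nu u)\,ds$, where $\nu$ is the outer normal to $L$.
\vskip3pt\noindent$\bullet$ $(M)_s=(M+s-1)!/(M-1)!$ for $s\in\ZE$; this is a rational function of $M$.
\vskip3pt\noindent$\bullet$ $f\lesssim g$ means that $f\le CM^Cg$ for all large $M$. The constant $C$ may change from line to line.

\subsection{The Green function and the Schottky double.}
Let $\phi$ and $A=(A_1,\dots,A_n)$ be multivalued holomorphic functions with real parts $G$ and $\omega$. Along $\Gamma_l$, $\phi$ increases by $2\pi i\varpi_l$ and $A_j$ by $i\Pi_{lj}$. The real matrix $\Pi=(\Pi_{lj})_{l,j=1}^n$ is negative definite.

Let $X$ be the double of $\hO$. It is a compact Riemann surface of genus $n$, with an anticonformal involution $\iota$ whose fixed set is $\Gamma$. The differentials $d\phi,dA_1,\dots,dA_n$ are imaginary along $\Gamma$ and extend to $X$ by reflection. They form a basis of the space $\mathscr W$ of differentials which are holomorphic except for at most simple poles at $\infty$ and $\iota\infty$. We denote their real span by $\mathscr W_\RE$.

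The differential $d\phi$ has $n$ zeros $c_1,\dots,c_n$ in $\Omega$. Multivalued functions are evaluated near $c_j$ by continuation along a fixed path from $\infty$. We set $\eta_j=\Im\phi(c_j)/2\pi$.

\begin{definition}\label{def}
$K$ is \emph{non-degenerate} if the $c_j$ are distinct. It is \emph{non-resonant} if, moreover, the numbers
$$\varpi_0,\dots,\varpi_n,\ \eta_2-\eta_1,\dots,\eta_n-\eta_1$$
are linearly independent over $\mathbb Q$.
\end{definition}
Both properties depend only on the conformal type of $(\hO,\infty)$.

\begin{lemma}
In the $C^\infty$ topology, the non-degenerate obstacles form a dense open set and the non-resonant ones a dense $G_\delta$ set.
\end{lemma}
\begin{proof}
The quantities above depend continuously on $K$, so only density needs a proof. Choose $z_j$ inside $\Gamma_j$ and a small $\delta>0$. Let
$$\widetilde G=G-\delta+\sum_jt_j\log|z-z_j|+\Re P\big((z-z_0)^{-1}\big),$$
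where $\sum t_j=0$ and $P$ is a polynomial of degree at most $n$. For small $(t,P)$, this is the Green function of an obstacle close to $K$. A linear $P$ makes the critical points simple: it suffices that its slope be a regular value of $(z-z_0)^2\phi'$. After that, $\varpi_j$ varies by $t_j$, and the first variation of $2\pi\eta_j$ with respect to $P$ is $\Im \dot P((c_j-z_0)^{-1})$. Hence $(t,P)\mapsto(\varpi,\eta_j-\eta_1)$ is a submersion, and almost every nearby $(t,P)$ gives a non-resonant obstacle.
\end{proof}

\begin{lemma}\label{bir}
If $K$ is non-resonant and $n\ge2$, then $\mathscr W$ maps $X$ birationally onto a curve in $\mathbb P^n$.
\end{lemma}
\begin{proof}
By Riemann--Roch, distinct points $p,q$ have the same image only if $p+q\sim\infty+\iota\infty$. If the map is not birational, there is thus a function of degree two with poles $\infty,\iota\infty$, and we may take it real on $\Gamma$. It maps $\hO$ conformally onto the complement of $n+1$ real intervals and fixes $\infty$. In this model the $c_j$ lie in the gaps. Moreover, $\Im\phi$ is constant on each gap and changes by $\pm\pi\varpi_l$ along one side of the $l$-th interval. So $2(\eta_2-\eta_1)\in\sum\ZE\varpi_l$, which is excluded.
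\end{proof}

\subsection{The Far Field Operator.}
Given $\sa\in\ell^2(\ZE)$, let $v$ be the corresponding Herglotz wave, and let $w$ be the radiating solution in $\Omega$ with $v+w=0$ on $\Gamma$:
\be\label{vw}
v=\sum_m\sa_mJ_{|m|}(kr)e^{im\vartheta},\qquad w=\sum_m\sbb_mH^{(1)}_{|m|}(kr)e^{im\vartheta}\quad(r\text{ large}).
\ee
We set $F\sa\equiv F^K_k\sa:=\sbb$. Up to unitary equivalence, $S_k=1+2F$ is the Scattering Matrix and $F$ is a constant multiple of the usual Far Field Operator (see \cite{CK}). Since $S_k$ is unitary, the trace-class operator $F$ is normal and $\|F\|\le1$. Congruent obstacles give unitarily equivalent operators. Eigenvalues are always counted with multiplicity.

\section{Direct Scattering Theory for large angular momenta.}\label{direct}
In this section $K$ is non-degenerate and $k^2$ is not a Dirichlet eigenvalue of $-\Delta$ in $K$. After a dilation, which rescales $k$, and a translation, we may assume
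$$\phi=\log z+O(z^{-2})\quad\text{at infinity}.$$
In particular $K$ has capacity one. We set
$$\rho_M=\frac{(k/2)^M}{M!},\qquad\Lambda_M=\pi M\rho_M^2 .$$
Fix $R_0$ large, so that for $R\ge R_0$ the curve $L_R=\{G=\log R\}$ bounds a convex domain $D_R\ni0$. Let $R_1=2R_0$ and $R_2=4R_0$.

\subsection{A priori estimates.}
\begin{lemma}\label{apriori}
With the notation \eqref{vw}, let $\mathcal N=\|v\|_{H^1(K)}+\|w\|_{H^1(\Omega\cap D_{R_2})}$ and $\sbb^{M}=(\sbb_m)_{|m|\le M}$. Then:
\begin{enumerate}
\item $\mathcal N^2\le C\|\sa\|\|\sbb\|$;
\item $|v|+|\nabla v|\lesssim e^{MG}(\mathcal N+\rho_M\|\sa\|)$ for $0\le G\le\log R_2$;
\item $|w|+|\nabla w|\lesssim e^{-MG}(\mathcal N+\rho_M^{-1}\|\sbb^M\|)$ for $1/M\le G\le\log R_2$;
\item the $(2M+2)$-th singular value of $F$ is $\lesssim\Lambda_M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=v|\Gamma$. By the hypothesis on $k$, $\mathcal N\le C\|g\|_{H^{1/2}}$. By Green's formula, $-\Re[w,\bar v]_\Gamma$ equals $\mathcal N^2$ plus a compact quadratic form in $g$. By the Wronskian relation, $|[w,\bar v]_\Gamma|\le4\|\sa\|\|\sbb\|$. The map $g\mapsto\sbb$ is injective by Rellich's lemma, so the compact form is at most $\delta\|g\|^2_{H^{1/2}}+C_\delta\|\sbb\|^2$ for every $\delta>0$. This proves (1).

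For $m\ge0$ let
$$j_m=\rho_m^{-1}J_m(kr)e^{im\vartheta}=\sum_{p\ge0}\frac{(-\kappa\bar z)^pz^{m+p}}{p!\,(m+1)_p}.$$
Vekua's operator (see \cite{Ve})
$$\mathcal VH(z)=H(z)-\int_0^1H(tz)\,\partial_tJ_0(kr\sqrt{1-t}\,)\,dt$$
is an automorphism of $C^1(\overline D_R)$, whose norm we denote by $|\cdot|_R$. It maps harmonic functions onto Helmholtz solutions, and $z^m$ to $j_m$. Let $\Phi_m$ be the $m$-th Faber polynomial, that is, the polynomial part of $e^{m\phi}$. Set $v_m=\mathcal V\Phi_m$ and $v_{-m}=\bar v_m$.

For $R_1\le R\le R_2$ one has $|v_m|_R\le C(1+|m|)R^{|m|}$. Any solution $u\in C^1(\overline D_R)$ has a Faber expansion $u=\sum t_mv_m$ in $D_R$, with $|t_m|\le CR^{-|m|}|u|_R$. For $u=v$, moving the Cauchy integral for $t_m$ to the circle $r=2|m|/k$ gives $|t_m|\le C(1+|m|)\rho_{|m|}\|\sa\|$. Cauchy's estimate on $r=\sqrt m$ bounds the coefficient of $z^{m-s}$ in $\Phi_m$ by $Cm^{s/2}$. Hence $v_m$ is a Herglotz wave whose coefficients have indices in $[-|m|,|m|]$ and norm at most $C\rho_{|m|}^{-1}$.

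Let $|w|_{L}=\sup_L(|w|+|\nabla w|)$. Splitting Faber expansions at $|m|=M$, we get
\begin{align}
|v|_{R_2}&\lesssim2^M|v|_{R_1}+R_2^M\rho_M\|\sa\|,\label{e1}\\
|w|_{L_{R_2}}&\lesssim2^{-M}|w|_{L_{R_1}}+R_2^{-M}\rho_M^{-1}\|\sbb^M\|,\label{e2}\\
\|\sbb\|&\lesssim\rho_MR_1^M|w|_{L_{R_1}}\qquad\text{if }\sbb^M=0.\label{e3}
\end{align}
For the last two, expand $u$ in $[w,u]_{L_{R_1}}$. In \eqref{e3}, $u$ is an arbitrary Herglotz wave. In \eqref{e2}, $u$ is the fundamental solution with pole on $L_{R_2}$, or its derivative. Its coefficients are $O(|m|^CR_2^{-|m|})$, as one sees by taking $R=R_2-1/|m|$.

Next we use an inequality of Dong \cite{Do}. If $u$ is a real solution and $q=|\partial u|^2+\kappa u^2/2$, then
$$\partial q=\partial^2u\,\db u,\qquad\partial\db q=|\partial^2u|^2-\kappa|\partial u|^2 .$$
Therefore $\log q+\kappa|z|^2$ is subharmonic. Extend $G$ smoothly across $\Gamma$, so that $M\Delta G$ is bounded where $-1/M\le G\le0$. Let $M_\pm=M\pm C_1\log M$ and
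\begin{align*}
\mathcal X&=\sup\{e^{-M_+G}(|v|+|\nabla v|):-1/M\le G\le\log R_2\},\\
\mathcal Y&=\sup\{e^{M_-G}(|w|+|\nabla w|):1/M\le G\le\log R_2\}.
\end{align*}
Apply the maximum principle to real and imaginary parts, and use interior estimates on $G=\mp1/M$. By \eqref{e1} and \eqref{e2},
$$\mathcal X\lesssim\mathcal N+2^{-C_1\log M}\mathcal X+\rho_M\|\sa\|,\qquad
\mathcal Y\lesssim\mathcal N+2^{-C_1\log M}\mathcal Y+\rho_M^{-1}\|\sbb^M\|.$$
The powers of $M$ implicit here do not depend on $C_1$. Taking $C_1$ large gives (2) and (3).

Finally, on the subspace $\sbb^M=0$, which has codimension at most $2M+1$, \eqref{e3}, (3) and (1) give $\|\sbb\|\lesssim\rho_M^2\|\sa\|$. This is (4).
\end{proof}

\subsection{Formal solutions.}
We look for Dirichlet solutions of the form
\be\label{ansatz}
u^+-u^-,\qquad u^\pm=a^\pm e^{\pm M\phi}+b^\pm e^{\pm M\bar\phi},
\ee
whose amplitudes are power series in $h=1/M$. For later use we let the phase vary. For small $\ve\in\RE^n$ set
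$$\phi_\ve=\phi+\ve\cdot A .$$
Near its critical points $c_j(\ve)$ write $\phi_\ve=\phi_\ve(c_j(\ve))+\zeta^2/2$. Near infinity write
$$\phi_\ve=\gamma_\ve+\log Z+O(Z^{-2}),\qquad Z=z-z_\ve,$$
so that $\gamma_\ve=\ve\cdot A(\infty)$ and $z_\ve=O(\ve)$.

For $\chi\in\CO^n$, let $\mathscr O_\chi$ be the space of multivalued meromorphic functions on $\hO$ which are smooth up to $\Gamma$, have poles only at the $c_j(\ve)$ and at $\infty$, and are multiplied by $e^{-2\pi i\chi_j}$ along $\Gamma_j$, $1\le j\le n$.

We need two formal series:
$$\se(\zeta)=\sum_{l\ge0}(2l-1)!!\,h^l\zeta^{-2l-1},\qquad E=\exp\frac{\phi_\ve-\gamma_\ve-\log Z}{h}.$$
The first satisfies $(h\partial_\zeta+\zeta)\se=1$. To interpret the second, give $h^rZ^s$ ($r,s\in\ZE$) the weight $r-3s/4$. Let $\mathscr S$ be the ring of series which have finitely many terms below each weight. Then $E\in\mathscr S$, and $E-1$ has weight at least $1/2$. We use the same conventions for series in $\bar Z$.

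\begin{definition}
Let $\chi\in\CO^n$ and $\sigma\in(\CO\backslash\{0\})^n$. A \emph{formal solution} with parameters $(\ve,\chi,\sigma)$ consists of a matrix $\mu=\sum h^r\mu_r\in GL_2(\CO[[h]])$ and of series $a^\pm=\sum_{r\ge0} h^ra_r^\pm$, $b^\pm=\sum_{r\ge0} h^rb_r^\pm$ with values in row vectors of length two. The entries of $a^\pm_r$ lie in $\mathscr O_{\pm\chi}[\bar z]$, those of $\overline{b^\pm_r}$ lie in $\mathscr O_{\pm\bar\chi}[\bar z]$, and the following conditions hold.
\vskip3pt\noindent(F1) In $\Omega$,
$$(h\partial\pm\phi_\ve')\db a^\pm+h\kappa a^\pm=0,\qquad(h\db\pm\overline{\phi_\ve'})\partial b^\pm+h\kappa b^\pm=0.$$
(F2) On $\Gamma$, $a^+=b^-$ and $b^+=a^-$.
\vskip3pt\noindent(F3) Near each $c_j(\ve)$,
\begin{align*}
a^+&=\mathcal A^++\sigma_j^{-1}\mathcal C^+\se(\zeta),&b^+&=\mathcal B^++\sigma_j\mathcal C^+\se(\bar\zeta),\\
a^-&=\mathcal A^-+\sigma_j\mathcal C^-\se(i\zeta),&b^-&=\mathcal B^-+\sigma_j^{-1}\mathcal C^-\se(-i\bar\zeta).
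\end{align*}
Here $\mathcal A^\pm,\mathcal B^\pm,\mathcal C^\pm$ are power series in $h$ with real-analytic coefficients, and $(\partial\db+\kappa)\mathcal C^\pm=0$.
\vskip3pt\noindent(F4) The expansions at infinity of $p=a^+|_{\bar Z=0}$ and $\tilde p=b^-|_{Z=0}$ belong to $\mathscr S$. Writing $Ep=\sum\alpha_sZ^s$ and $\bar E^{-1}\tilde p=\sum\beta_s\bar Z^{-s}$, one has
\be\label{F4}
\kappa^s\beta_s=(M)_s(M+1)_s\,\alpha_s\,\mu,\qquad s\in\ZE .
\ee
The same holds for the pair $(b^+,a^-)$, with the same $\mu$ and with $Z,E$ and $\bar Z,\bar E$ interchanged.
\vskip3pt\noindent(F5) The constant terms at infinity of $a^+|_{\bar Z=0}$ and of $b^+|_{Z=0}$ are the rows of a matrix in $GL_2(\CO[[h]])$.
\end{definition}

The solution is \emph{normalized} if the matrix in (F5) is the identity. Any solution can be normalized by a right multiplication, which conjugates $\mu$. Condition (F3) will allow us to smooth \eqref{ansatz} at the critical points. Condition (F4) says that the $Y_m$-coefficients of \eqref{ansatz} are $\Lambda_M\mu$ times its $J_m$-coefficients.

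Let $r_j$ denote the coefficient of $1/\zeta$, or of $1/\bar\zeta$, at $c_j(\ve)$. The \emph{leading problem} asks for meromorphic $a_0^\pm$ and antimeromorphic $b_0^\pm$ which have the above multipliers, are regular at $\infty$, have at most simple poles at the $c_j(\ve)$, and satisfy (F2) and
\be\label{lead}
\sigma_jr_j(a_0^+)=\sigma_j^{-1}r_j(b_0^+),\qquad\sigma_j^{-1}r_j(a_0^-)=-\sigma_jr_j(b_0^-).
\ee
The values $a_0^+(\infty)$ and $b_0^+(\infty)$ are prescribed.

By (F2), each of the pairs $(a_0^+,b_0^-)$ and $(a_0^-,b_0^+)$ is a section of a line bundle of degree $2n$ on $X$. Such a bundle has $\dim H^0=n+1$ and $H^1=0$. So the leading problem is a square linear system. We call $(\ve,\chi,\sigma)$ \emph{regular} if this system is uniquely solvable and the resulting map
$$\mu_0:(a_0^+(\infty),b_0^+(\infty))\mapsto(b_0^-(\infty),a_0^-(\infty))$$
is invertible. We call the parameters \emph{real} if $\chi\in\RE^n$ and $|\sigma_j|=1$.

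Let $\mathscr H_\chi\subset\mathscr O_\chi$ consist of the functions which are regular at $\infty$ and have at most simple poles. Let $d\omega=d\phi_\ve/2\pi i$; this is a positive measure on $\Gamma$.

\begin{lemma}\label{real}
Real parameters are regular. For them, the solution of the leading problem with data $(a,\bar a)$, $a\in\CO$, has $b_0^\pm=\overline{a_0^\pm}$. Write $f=a_0^+$ and $f^*=a_0^-$. Then $\mu_0$ is the complexification of the real-linear map $a\mapsto\overline{f^*(\infty)}$. This map is symmetric and positive, with quadratic form
\be\label{min}
\mathsf q(a)=\min\Big\{\int_\Gamma|g|^2d\omega:\ g\in\mathscr H_\chi,\ g(\infty)=a,\ \sigma_jr_j(g)\in\RE\Big\}.
\ee
The minimizer is $f$.
\end{lemma}
\begin{proof}
The problem is invariant under $(a_0^\pm,b_0^\pm)\mapsto(\overline{b_0^\pm},\overline{a_0^\pm})$, so it suffices to consider invariant solutions. For these, $f^*=\bar f$ on $\Gamma$, $\sigma_jr_j(f)\in\RE$ and $\sigma_j^{-1}r_j(f^*)\in i\RE$. For $g\in\mathscr H_\chi$ the residue theorem gives
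\be\label{pair}
\int_\Gamma g\bar f\,d\omega=g(\infty)f^*(\infty)-\sum_jr_j(g)r_j(f^*).
\ee
The sum is imaginary if all $\sigma_jr_j(g)$ are real. Taking $g=f$ gives uniqueness and positivity. Taking for $g$ another solution gives symmetry. Taking $g(\infty)=0$ gives minimality.
\end{proof}

For fixed $\ve$, the regular $(\chi,\sigma)$ therefore form the complement of a proper analytic subset. In particular they form a connected set.

\begin{lemma}\label{formal}
For regular parameters there is a unique normalized formal solution. Its coefficients are smooth in $\ve$ and holomorphic in $(\chi,\sigma)$, and its terms of order zero solve the leading problem. Modulo $h^2$, $p$ and $\tilde p$ are regular at $\infty$ and $\tilde p(\infty)=p(\infty)\mu$; the same holds for the other pair.
\end{lemma}
\begin{proof}
\emph{Infinity.} Let $P_+$ retain the positive powers of $Z$ or $\bar Z$. Regard $\mu$ and the regular parts $(1-P_+)p$, $(1-P_+)\tilde p$ as given. Since $P_+p=P_+(E^{-1}P_+(Ep))$, and likewise for $\tilde p$, the equations \eqref{F4} with $s\ne0$ form a fixed point problem for the principal parts $P_+p,P_+\tilde p$. For $s\ge1$ these equations turn a term $h^r\bar Z^{-s}$ into $h^{r+2s}Z^s$ times a unit, and symmetrically. This raises the weight by $s/2$. So there is a unique fixed point in $\mathscr S$, and it has weight at least one.

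Consequently the principal parts are $O(h^2)$. So are their contributions to $\alpha_0$ and $\beta_0$, which have weight at least $3/2$. In the same way, changing the given data by $O(h^r)$ changes these quantities by $O(h^{r+2})$. Hence, at order $r$, (F4) prescribes the principal parts at $\infty$ in terms of lower orders, and its equations with $s=0$ define $\mu_r$. This also proves the last assertion.

\emph{Critical points.} We treat the sign $+$; the other one is identical. In view of (F3), equation (F1) becomes
$$(h\partial_\zeta+\zeta)\partial_{\bar\zeta}\mathcal A+\sigma_j^{-1}\partial_{\bar\zeta}\mathcal C+h\kappa|dz/d\zeta|^2\mathcal A=0,$$
together with the analogous equation for $\mathcal B$. Treat $\zeta$ and $\bar\zeta$ as independent variables. At order $r$, these equations are solvable for $\mathcal A_r,\mathcal B_r$ exactly when $\partial_{\bar\zeta}\mathcal C_r|_{\zeta=0}$ and $\partial_\zeta\mathcal C_r|_{\bar\zeta=0}$ take values determined by lower orders. This Goursat problem for the Helmholtz equation determines $\mathcal C_r$ up to a multiple of $J_0(k|z-c_j(\ve)|)$. Then $\mathcal A_r$ is determined up to a holomorphic function and $\mathcal B_r$ up to an antiholomorphic one. So local solutions $(a_r^+,b_r^+)$ exist. They are determined up to an arbitrary meromorphic--antimeromorphic pair with simple poles satisfying \eqref{lead}.

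\emph{Induction.} Equation (F1) gives $\db a_r^\pm$ and $\partial b_r^\pm$ in terms of order $r-1$. Integrating polynomials in $\bar z$ or $z$ determines $a_r^\pm,b_r^\pm$ up to meromorphic, respectively antimeromorphic, functions. For these, (F2) prescribes a smooth jump across $\Gamma\subset X$. Conditions (F3) and (F4) prescribe their principal parts, modulo simple poles at the critical points. This Cousin problem is solvable because $H^1=0$. The remaining conditions, on the residues and on the values at $\infty$, form an inhomogeneous leading problem, which has a unique solution. Every step has the stated dependence on the parameters.
\end{proof}

The proof also applies when $\sigma$ is a power series in $h$ with a regular constant term; the solution is then obtained by substitution. We set
$$d(\ve,\chi,\sigma;h)=\det\mu=\sum_{r\ge0}h^rd_r(\ve,\chi,\sigma).$$
The substitution $(a^\pm,b^\pm,\sigma)\mapsto(t^{\mp1}a^\pm,t^{\pm1}b^\pm,t\sigma)$ preserves formal solutions. Hence, for real parameters and $n\ge1$, $d_r$ depends only on $\ve$ and on
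$$x=\Big(\chi,\ \frac1{2\pi}\arg\frac{\sigma_j}{\sigma_1}\Big)\in\mathbb T=\RE^{2n-1}/\ZE^{2n-1}.$$
For $n=0$, $\mathbb T$ is a point. The parameters which occur in \eqref{ansatz} are $\ve=0$, $\chi=M\varpi$ and $\sigma_j=e^{2\pi iM\eta_j}$. They correspond to $x=Mx_1$, where $x_1=(\varpi,\eta_j-\eta_1)$.

\subsection{The eigenvalues of the Far Field Operator.}
\begin{theorem}\label{asym}
Apart from finitely many, the nonzero eigenvalues of $F$ form pairs $\lambda_M^\pm$, $M\ge M_0$, with $c\le|\lambda_M^\pm|/\Lambda_M\le1/c$ for some $c>0$. For every $J$,
$$-\frac{\lambda_M^+\lambda_M^-}{\Lambda_M^2}=\sum_{r<J}d_r(0,Mx_1)M^{-r}+O(M^{-J}).$$
\end{theorem}
\begin{proof}
Take the normalized formal solution with the parameters just indicated, and truncate it at order $h^\ell$. We call a quantity \emph{negligible} if it is $O(M^{-\ell'})$, where $\ell'\to\infty$ as $\ell\to\infty$. The estimates below are uniform because the real parameters range over a compact torus.

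\emph{Step 1: approximate solutions.} The functions $u^\pm$ in \eqref{ansatz} are single-valued. Since $\bar\phi=-\phi$ on $\Gamma$, they agree there. Let
$$\mathcal D(\zeta)=\frac2h\Re\int_0^\zeta e^{t^2/2h}dt .$$
The lower limit can be replaced by $\pm i\infty$, and we do so for $\pm\Im\zeta\ge0$. The asymptotics of the error function then show that $\mathcal D=O(h^{-1}|e^{\zeta^2/2h}|)$. They also show that, away from $0$ and uniformly in $\arg\zeta$,
$$\mathcal D\sim\se(\zeta)e^{\zeta^2/2h}+\se(\bar\zeta)e^{\bar\zeta^2/2h}.$$
Near $c_j$ we replace $u^+$, by means of a cut-off function, with
$$\mathcal A^+e^{M\phi}+\mathcal B^+e^{M\bar\phi}+e^{MG(c_j)}\mathcal C^+\mathcal D(\zeta).$$
We treat $u^-$ similarly, using $\mathcal D(i\zeta)$. Since $h\partial_\zeta\mathcal D=e^{\zeta^2/2h}$, (F1) and (F3) show that $e^{\mp MG}(\Delta+k^2)u^\pm$ is negligible on $\Omega\cap D_{R_2}$.

Next extend the phase and the amplitudes of $u^+$ smoothly across $\Gamma$, and cut off in a collar where $G<0$. The equations hold to infinite order at $\Gamma$, and $\partial_\nu G>0$ there. So $(\Delta+k^2)u^+$ is negligible in $K$.

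\emph{Step 2: Bessel coefficients.} Compute $\alpha_s,\beta_s$ from the truncated $p,\tilde p$. Let $y_m=-\pi m\rho_mY_m(kr)e^{im\vartheta}$ and
$$U^+=\sum_{s\ge-M}\alpha_sj_{M+s},\qquad U^-=\sum_s\beta_sy_{M+s}.$$
We have $U^+=\sum_l(-\kappa\bar z)^lI^lP/l!$, where $P$ is the polynomial part of $e^{M\phi}p$ and $I$ is integration from $0$. Similarly, the series for $Y_m$ shows that near $L_{R_2}$
$$U^-=\sum_{l\le M/2}(-\kappa z)^l\bar I^{\,l}(e^{-M\bar\phi}\tilde p)/l!+O(M^{-M/4}),$$
where $\bar I$ is integration in $\bar z$ from $\infty$. We integrate along rays, on which $r\partial_rG\ge3/4$ outside $D_{R_0}$. Near $L_{R_2}$ the $l$-fold integrals are $O((Ch)^le^{\pm MG})$, and integration by parts expands them in powers of $h$. The resulting amplitudes solve (F1) and have the data $p,\tilde p$, which determine them. Hence $R_2^{-M}(U^+-a^+e^{M\phi})$ and $R_2^M(U^--b^-e^{-M\bar\phi})$ are negligible on $L_{R_2}$, together with their gradients.

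The other pair is treated in the same way and contributes the negative modes. Thus, on $L_{R_2}$ and up to such errors,
$$u^+=\rho_M^{-1}\sum_m\hat\sa_mJ_{|m|}(kr)e^{im\vartheta},\qquad
u^-=-\Lambda_M\rho_M^{-1}\sum_m\hat\sbb_mY_{|m|}(kr)e^{im\vartheta}.$$
The contributions of the first pair are
$$\hat\sa_{M+s}=(2/k)^s(M+1)_s\alpha_s,\qquad\hat\sbb_{M+s}=(k/2)^s\beta_s/(M)_s .$$

We claim that $\hat\sbb-\hat\sa\mu$ is negligible in $\ell^2$. For the untruncated series it vanishes, by \eqref{F4}. A term $h^rz^s$ or $h^r\bar z^s$ contributes $O(M^{s-r})$ to $\hat\sa$ or $\hat\sbb$. The series $Ep$ and $\bar E^{-1}\tilde p$ converge also for the weight $r-s$. This is clear for the terms with $s\le0$, and it follows for the others because \eqref{F4} preserves that weight. So $p$ and $\tilde p$ converge for it too, and truncation has a negligible effect for $|s|\le2\ell$.

The truncated series contain no powers higher than $2\ell$. For $s>2\ell$, Cauchy's estimate on $r=\sqrt M$ gives $|\alpha_{-s}|+|\beta_s|\le CM^{s/2}$. The remaining entries of $\hat\sa,\hat\sbb$ are therefore $O((C/\sqrt M)^{s})$, and the claim follows. The same count shows that the columns of $\hat\sa$ differ by $O(h)$ from the basis vectors of $\ell^2$ with indices $\pm M$.

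\emph{Step 3: Green's formula.} Let $\sa\in\ell^2$ be arbitrary, with $v,w$ as in \eqref{vw}. Both $u^+-u^-$ and $v+w$ vanish on $\Gamma$. Hence
$$[u^+,w]_\Gamma-[u^-,v]_\Gamma=[u^-,w]_\Gamma-[u^+,v]_\Gamma .$$
Move the first three brackets to $L_{R_2}$, and write the last as an integral over $K$. By Step 1 and Lemma \ref{apriori}, the volume integrals and $[u^-,w]_{L_{R_2}}$ are negligible multiples of $\rho_M\|\sa\|+\rho_M^{-1}\|F\sa\|$. In the layer $G<1/M$ we use here the $L^2$ bound for $w$ given by $\mathcal N$.

The two remaining brackets are computed by Step 2 and the Wronskian relations. Define the row vector $T\sa=\sum_m\hat\sa_m\sa_{-m}$. We obtain $TT^*=1+O(h)$ and
\be\label{T}
\|iTF\sa-\Lambda_M(T\sa)\mu\|\le CM^{-\ell'}\big(\Lambda_M\|\sa\|+\|F\sa\|\big).
\ee

\emph{Step 4: counting.} Let $e_j$ be an orthonormal eigenbasis of $F$, with eigenvalues $\lambda_j$. By \eqref{T},
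$$(Te_j)(i\lambda_j-\Lambda_M\mu)=(\Lambda_M+|\lambda_j|)\,T_1e_j,$$
where $T_1$ has rank at most two and negligible norm. Choose $c$ so that the singular values of $\mu$ lie in $[2c,1/2c]$, and let $I_M=[c\Lambda_M,\Lambda_M/c]$. If $|\lambda_j|\notin I_M$, then $\|Te_j\|\le C\|T_1e_j\|$. So $T$ has negligible Hilbert--Schmidt norm on the span of these $e_j$. Therefore at least two eigenvalues have modulus in $I_M$.

The intervals $I_M$ are disjoint for large $M$, since $\Lambda_{M+1}/\Lambda_M=O(M^{-2})$. By Lemma \ref{apriori}(4), at most $2M+C$ eigenvalues have modulus at least $c\Lambda_M$. Hence $I_M$ contains exactly two for large $M$, and only finitely many nonzero eigenvalues are left over. On the span of the two eigenvectors $T$ is almost unitary. By \eqref{T}, it conjugates $iF/\Lambda_M$ to $\mu$ up to a negligible error. Taking determinants concludes the proof.
\end{proof}

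\subsection{The leading coefficient.}
Let $n\ge1$ and $\ve=0$. As $b$-cycles on $X$ we take $\Gamma_1,\dots,\Gamma_n$. As $a$-cycles we take the doubles of disjoint arcs joining $\Gamma_0$ to these curves. Let $\theta$, $\mathfrak a$ and $\mathcal E$ be the corresponding theta function, Abel map and prime form (see \cite{Fay}). The normalized differentials are $\pm dA_j/2$. Hence $\iota$ acts on the Jacobian by $\chi\mapsto-\bar\chi$, and
$$\mathfrak a(\iota p)-\mathfrak a(p)=\pm\omega(p).$$
Since $e^\phi$ has divisor $\iota\infty-\infty$ and multipliers $e^{2\pi i\varpi_j}$ along the $b$-cycles, $\mathfrak a(\iota\infty)-\mathfrak a(\infty)\equiv\varpi$ modulo $\ZE^n$.

Let $\mathcal P=\{\nu\in[-1,1]^n:\sum\nu_j=0\}$. Its vertices have entries $\pm1$, except for one zero entry when $n$ is odd.

\begin{lemma}\label{theta}
One has $d_0(0,x)=C\,\tau(x+x_1)/\tau(x)$, where
$$\tau(x)=\sum_{\nu\in\mathcal P\cap\ZE^n}\tau_\nu(\chi)\sigma^{2\nu}$$
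has no zeros on $\mathbb T$ and the $\tau_\nu$ are entire. If $\nu$ is a vertex of $\mathcal P$, then
\be\label{vertex}
\tau_\nu(\chi)=C_\nu\,\theta(\chi+\xi_1)\theta(\chi+\xi_2),\qquad C_\nu\ne0,
\ee
where $\xi_2-\xi_1$ is either $0$ or $\pm\omega(c_m)$ for some $m$.
\end{lemma}
\begin{proof}
Set $c_0=\infty$ and $r_0(g)=g(\infty)$. Let $H(\chi)$ be the Hermitian matrix of the form
$$(r_0,\dots,r_n)\mapsto\min\Big\{\int_\Gamma|g|^2d\omega:\ g\in\mathscr H_\chi,\ r_j(g)=r_j\Big\}.$$
Consider the $(n+1)$-dimensional space of those $f\in\mathscr H_\chi$ for which $\bar f|\Gamma$ extends to some $f^*\in\mathscr H_{-\chi}$. By \eqref{pair}, the $r_j$ are coordinates on it and it consists of the minimizers. Let $f_l$ be the dual basis, continued to $X$. Again by \eqref{pair}, $H_{jl}$ is a fixed multiple of the value ($j=0$) or of the residue ($j\ge1$) of $f_l$ at $\iota c_j$.

Choose a half-differential $\mathsf s$ with divisor $\iota c_1+\dots+\iota c_n-\infty$, trivial multipliers along the $a$-cycles, and multipliers $e^{-2\pi i\xi}$ along the $b$-cycles. Then $\theta(\chi+\xi)\ne0$ for real $\chi$, since no nonzero $f$ has all $r_j(f)=0$. Comparing poles and multipliers gives
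$$f_l(p)=C_l\,\frac{\theta(\chi+\xi+\mathfrak a(p)-\mathfrak a(c_l))}{\theta(\chi+\xi)\,\mathcal E(p,c_l)\,\mathsf s(p)},$$
with $C_l$ independent of $\chi$. Fay's determinant identity \cite[Corollary 2.19]{Fay} now gives, for every minor,
\be\label{minor}
\det H_{IJ}=C_{IJ}\,\frac{\theta\big(\chi+\xi+\sum_{I}\mathfrak a(\iota c_j)-\sum_J\mathfrak a(c_l)\big)}{\theta(\chi+\xi)},\qquad C_{IJ}\ne0 .
\ee

Restrict the form to $r_0=a\in\CO$ and $r_j=\bar\sigma_jt_j$, $t\in\RE^n$. Let $B(x)$ be the real matrix of its restriction to $a=0$. Minimizing over $t$ gives $\mathsf q$, which has determinant $d_0$. Multiplication by $e^{-\phi}$ maps $\mathscr H_\chi$ isometrically onto the functions in $\mathscr H_{\chi+\varpi}$ which vanish at $\infty$. So minimizing over $a$ gives the form $B(x+x_1)$ in the variables $e^{-G(c_j)}t_j$. Computing the full determinant in these two ways,
$$d_0(0,x)\det B(x)=H_{00}^2\,e^{-2\sum_{j\ge1} G(c_j)}\det B(x+x_1).$$
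By \eqref{minor} for $H_{00}$, the first claim holds with $\tau=\theta(\chi+\xi)^2\det B$.

Finally, $2B_{jl}=\sigma_jH_{jl}\sigma_l^{-1}+\sigma_j^{-1}H_{lj}\sigma_l$. Hence
$$2^n\det B=\sum_{|I|=|J|}(-1)^{\sum I+\sum J}\det H_{IJ}\det H_{J^cI^c}\,\sigma^{2(1_I-1_J)},$$
where $I,J\subset\{1,\dots,n\}$. For $n$ even, a vertex $\nu$ arises from one term, with $J=I^c$. For $n$ odd and $\nu_m=0$, it arises from two equal terms, indexed by $(I,J)$ and $(I\cup\{m\},J\cup\{m\})$. So \eqref{vertex} follows from \eqref{minor}.
\end{proof}

\begin{remark}\label{supp}
By the addition formula for $\theta$, the Fourier support of \eqref{vertex} is a nonempty union of cosets of $2\ZE^n$. Hence the Fourier support of $\tau$ affinely spans $\RE^{2n-1}$. For $n=0$ we set $\tau=1$.
\end{remark}

\section{Inverse Scattering from the eigenvalues of the Far Field Operator.}
In Subsections \ref{conf}--\ref{mono} we assume that $K$ is non-resonant with $n\ge3$, that $K'$ is non-degenerate with $n'\le n$, and that $k^2$ is a Dirichlet eigenvalue of neither. We also assume that $F^K_k$ and $F_k^{K'}$ have the same eigenvalues. Objects attached to $K'$ carry a prime; on $\phi_\ve$, $\psi$ and $u$ a prime denotes the derivative.

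\subsection{Recovering the conformal type.}\label{conf}
\begin{lemma}\label{torelli}
After an isometry of the plane is applied to $K'$, there is a conformal map $\psi:\Omega\to\Omega'$ with $\psi(z)=z+O(1/z)$.
\end{lemma}
\begin{proof}
By Theorem \ref{asym}, the $M$-th pair of $K$ is the $(M+m)$-th pair of $K'$, for some fixed $m$. For an obstacle of capacity $\mathsf c$, the $M$-th pair is comparable to $\mathsf c^{2M}\Lambda_M$. Thus $m=0$ and the capacities agree. We normalize both obstacles as in Section \ref{direct}.

The almost periodic sequences $d_0(0,Mx_1)$ and $d_0'(0,Mx_1')$ differ by $o(1)$, so they coincide. By Lemma \ref{theta},
$$\tau(Mx_1)=C_1C_2^M\tau'(Mx_1'),\qquad M\in\ZE,$$
and $|C_2|=1$ by boundedness. We compare the Fourier--Bohr expansions of the two sides. By non-resonance the frequencies $m\cdot x_1\in\RE/\ZE$, $m\in\ZE^{2n-1}$, are distinct. By Remark \ref{supp}, the differences of those which occur on the left generate a group of rank $2n-1$. Since $n'\le n$, this forces $n'=n$, and $K'$ is non-resonant too.

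We obtain a bijection $m\mapsto m'$ between the Fourier supports of $\tau$ and $\tau'$. It matches the coefficients up to the factor $C_1$, and $m\cdot x_1-m'\cdot x_1'$ is constant modulo $1$. It preserves integer affine relations in both directions, so it extends to an affine automorphism of $\RE^{2n-1}$.

Both supports lie in finitely many translates of $\RE^n\times\{0\}$, and both contain a coset of $2\ZE^n\times\{0\}$. So the linear part of the automorphism preserves $\RE^n\times\{0\}$. The induced affine map on the exponents $\nu$ preserves their convex hull $\mathcal P$, hence the set of its vertices. For a vertex $\nu$ we get
\be\label{tt}
\theta(\chi+\xi_1)\theta(\chi+\xi_2)=Ce^{2\pi il\cdot\chi}\,\theta'(\mathsf L\chi+\xi_1')\theta'(\mathsf L\chi+\xi_2'),\qquad\chi\in\CO^n,
\ee
with $\mathsf L\in GL_n(\RE)$ and $l\in\RE^n$. Moreover, by the relation between the frequencies, translation by $\delta=\varpi-\mathsf L^{-1}\varpi'$ multiplies the left side of \eqref{tt} by a constant.

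The zero set $\Theta\subset\CO^n$ of $\theta$ is irreducible. Indeed the theta divisor is an image of $X^{n-1}$, whose fundamental group maps onto the period lattice. The translations which preserve $\Theta$ are exactly the periods. By \eqref{tt}, $\mathsf L$ maps $\Theta$ to a translate of $\Theta'$. Hence it induces an isomorphism of principally polarized Jacobians.

Translation by $\delta$ either preserves or interchanges the components $\Theta-\xi_1$ and $\Theta-\xi_2$. An interchange of distinct components would give $2\omega(c_m)\in\ZE^n$. This is impossible, because the entries of $\omega(c_m)$ are positive with sum less than one. So $\delta$ is a period.

By the precise form of Torelli's theorem \cite[Theorem 12.1]{Mi}, $\mathsf L$ or $-\mathsf L$ is induced by an isomorphism $\mathsf T:X\to X'$. Since $\mathsf L$ is real, the automorphism $\mathsf T^{-1}\iota'\mathsf T\iota$ acts trivially on the Jacobian. It is therefore the identity, and $\mathsf T\Gamma=\Gamma'$. Since $\delta$ is a period,
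$$\mathsf T\iota\infty-\mathsf T\infty\sim\pm(\iota'\infty-\infty).$$
So $\mathsf T\infty\in\{\infty,\iota'\infty\}$, unless $X'$ is hyperelliptic and this holds after composing $\mathsf T$ with the hyperelliptic involution. That involution commutes with $\iota'$.

Composing with $\iota'$ if necessary, we get a conformal or anticonformal map $\hO\to\hO'$ which fixes $\infty$. In the second case we reflect $K'$. Since the capacities agree, a rotation and a translation give the stated normalization.
\end{proof}

From now on we identify $\Omega'$ with $\Omega$ through $\psi$, which is smooth up to the boundary. The two obstacles then share $\phi_\ve$, $\gamma_\ve$, $z_\ve$, $x_1$ and the leading problem.

\subsection{Moving the critical points.}\label{move}
\begin{lemma}\label{flat}
For real $(\chi,\sigma)$ and every $r$, the function $d_r-d_r'$ vanishes to infinite order at $\ve=0$.
\end{lemma}
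\begin{proof}
Every tail of the sequence $Mx_1$ is dense in $\mathbb T$. By Theorem \ref{asym} and induction on $r$, $d_r(0,\cdot)=d_r'(0,\cdot)$ on $\mathbb T$. By analytic continuation this holds for all regular $(\chi,\sigma)$.

Let $y\in\pi i\ZE^n$. Take the normalized solution with real parameters $(\ve,\chi,\sigma)$, expand it in Taylor series at $\ve=0$, and substitute $\ve=hy$. In conjugated quantities $\ve$ is treated as real before the substitution. Set
$$\hat a^\pm=e^{\pm y\cdot A}a^\pm,\qquad\hat b^\pm=e^{\pm y\cdot\bar A}b^\pm,\qquad\hat\mu=e^{-2y\cdot\varpi}\mu .$$
We claim that this is a formal solution with parameters $(0,\hat\chi,\hat\sigma)$. Here $\hat\chi=\chi-\Pi y/2\pi$, and $\hat\sigma$ is a power series in $h$ which is the same for $K$ and $K'$.

Condition (F1) holds because $\phi_\ve/h=\phi/h+y\cdot A$. Condition (F2) holds because $e^{y\cdot(A+\bar A)}=e^{2y\cdot\omega}=1$ on $\Gamma$.

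For (F3), let $\zeta_\ve$ be the coordinate at $c_j(\ve)$. Let $s=\exp\big((\phi_\ve(c_j(\ve))-\phi(c_j))/h\big)$, and define $s^*$ in the same way from $\bar\phi_\ve$. At $\ve=hy$ these are units of $\CO[[h]]$. From $(h\partial_\zeta+\zeta)\se=1$ we get
$$e^{y\cdot A}\se(\zeta_\ve)=s\,e^{(\zeta_\ve^2-\zeta_0^2)/2h}\se(\zeta_\ve)
=s\,\se(\zeta_0)+\frac sh\int_{\zeta_0}^{\zeta_\ve}e^{(t^2-\zeta_0^2)/2h}dt .$$
Since $\zeta_\ve-\zeta_0=O(h)$, the last term is a power series in $h$ with holomorphic coefficients. Similarly, the singular terms of $\hat b^+,\hat a^-,\hat b^-$ acquire the factors $s^*,1/s,1/s^*$. So (F3) holds with
$$\hat\sigma_j=\sigma_j(s^*/s)^{1/2},\qquad\hat{\mathcal C}^\pm=(ss^*)^{\pm1/2}\mathcal C^\pm .$$

For (F4), use the series for $j_\nu$ with $\nu\in M+\ZE$, and the formal series
$$y_\nu=\sum_{l\ge0}\frac{(-\kappa z)^l\bar z^{\,l-\nu}}{l!\,(1-\nu)_l}.$$
By (F1), condition (F4) says that $e^{(\phi_\ve-\gamma_\ve)/h}a^+$ and $e^{-(\bar\phi_\ve-\bar\gamma_\ve)/h}b^-$ form a pair
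\be\label{graph}
\Big(\sum_s\alpha_sj_{M+s},\ \sum_s\kappa^{-s}(M)_s(M+1)_s\,\alpha_s\mu\,y_{M+s}\Big),
\ee
evaluated at $z-z_\ve$. One has
$$\partial j_\nu=\nu j_{\nu-1},\quad\db j_\nu=\frac{-\kappa j_{\nu+1}}{\nu+1},\quad
\partial y_\nu=\frac{\kappa y_{\nu-1}}{\nu-1},\quad\db y_\nu=-\nu y_{\nu+1}.$$
Hence the closed set of pairs \eqref{graph} with data in $\mathscr S$ is stable under $\partial$ and $\db$. These operators lower weights by at most $1/4$, while $z_\ve,\bar z_\ve=O(h)$. So the translation $\exp(-z_\ve\partial-\bar z_\ve\db)$ converges in $\mathscr S$ and preserves that set. The constant factors multiply $\mu$ by $e^{-(\gamma_\ve+\bar\gamma_\ve)/h}=e^{-2y\cdot\varpi}$, and they do so for both pairs. This gives (F4).

At order zero our transformation is a bijection between the solutions of the two leading problems. So (F5) holds, the new parameters are regular, and the claim is proved. By uniqueness,
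$$d(0,\hat\chi,\hat\sigma;h)=e^{-4y\cdot\varpi}d(hy,\chi,\sigma;h),$$
and the same holds for $K'$. Hence $(d-d')(hy,\chi,\sigma;h)=0$. The coefficient of each power of $h$ is a polynomial in $y$ which vanishes on $\pi i\ZE^n$, so it vanishes identically. The coefficient of $y^\alpha h^{r+|\alpha|}$ is $\partial_\ve^\alpha(d_r-d'_r)|_{\ve=0}/\alpha!$.
\end{proof}

We now compute $d_1-d_1'$. Let
\be\label{V}
V=|z|^2-|\psi|^2+2\Re\mathfrak h,
\ee
where $\mathfrak h$ is multivalued holomorphic in $\Omega$ with single-valued real part. We choose it by solving an exterior Neumann problem, so that $\partial_\nu V=0$ on $\Gamma$ and $\mathfrak h=\varrho\log z+O(1)$ at infinity, with $\varrho\in\RE$.

\begin{lemma}\label{sum}
The function $\ve\mapsto\sum_jV(c_j(\ve))$ is constant near $0$.
\end{lemma}
\begin{proof}
Let $\mathscr R$ be the real vector space of meromorphic functions $g$ on $\hO$ which are real on $\Gamma$, have poles only at the $c_j(\ve)$, and satisfy there
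$$g=i\mathsf r_j(g)\zeta^{-2}+O(\zeta^{-1}),\qquad\mathsf r_j(g)\in\RE .$$
For $g\in\mathscr R$ set
$$\mathcal L(g)=\varrho\Re g(\infty)-\sum_j\Re\Res_{c_j(\ve)}\big(g\,V_\zeta|_{\bar\zeta=0}\,d\zeta\big).$$

Fix real parameters and $a\in\CO$, and apply the normalized solutions for $K$ and $K'$ to the column $(a,\bar a)$. By uniqueness, $b^\pm=\overline{a^\pm}$, the $\mathcal C^\pm$ are real, and each $\mu_r$ is the complexification of a real-linear map of $\CO$. With $f,f^*$ as in Lemma \ref{real}, $ff^*\in\mathscr R$. We first prove that
\be\label{first}
\Re\big(\bar a\,(\mu_1-\mu_1')a\big)=2\kappa\,\mathcal L(ff^*).
\ee

Let $\delta a^\pm$ be the difference between the coefficients $a_1^\pm$ for $K$ and for $K'$. Let $W=\partial V/\phi_\ve'$. Since $\partial\db V=1-|\psi'|^2$, (F1) shows that
$$g^+=\delta a^++\kappa Wf,\qquad g^-=\delta a^--\kappa Wf^*$$
are meromorphic. By the Neumann condition, $W$ is imaginary on $\Gamma$. So $g^-=\overline{g^+}$ there.

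Near infinity, (F1) gives $a_1^\pm=\mp\kappa\bar Za_0^\pm/\phi_\ve'+a_1^\pm|_{\bar Z=0}$. Moreover,
$$\partial\big(V-|z-z_\ve|^2+|\psi-z_\ve|^2\big)=\varrho/z+O(z^{-2}).$$
By the last assertion of Lemma \ref{formal}, $g^\pm$ are regular at $\infty$ and
$$g^+(\infty)=\kappa\varrho a,\qquad g^-(\infty)=\overline{(\mu_1-\mu_1')a}-\kappa\varrho f^*(\infty).$$

Near $c_j(\ve)$, $\mathcal C_0^\pm$ is a multiple of $J_0(k|z-c_j(\ve)|)$, so it is constant on $\bar\zeta=0$. This constant is the same for both obstacles. By (F3), $\delta a^\pm|_{\bar\zeta=0}$ therefore has at most a simple pole. Its residue lies in $\sigma_j^{-1}\RE$ for the sign $+$ and in $i\sigma_j\RE$ for the sign $-$.

The function $g^+f^*-fg^-$ is imaginary on $\Gamma$. Taking real parts in the residue theorem gives
$$\Re(g^+f^*-fg^-)(\infty)=\sum_j\Re\Res_{c_j(\ve)}\big((g^+f^*-fg^-)\,d\phi_\ve\big).$$
We compute the residues on $\bar\zeta=0$. The terms containing $\delta a^\pm$ have imaginary residues, and the others give $2\kappa ff^*V_\zeta\,d\zeta$. This proves \eqref{first}.

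By \eqref{first}, $d_1-d_1'=d_0\operatorname{tr}(\mu_0^{-1}(\mu_1-\mu_1'))$ is real-analytic in $\ve$. By Lemma \ref{flat} it vanishes for all small $\ve$.

Fix such an $\ve$. The functionals $\mathsf r_j(g)$ and $\int_{\Gamma_l}g\,d\omega$ separate the points of $\mathscr R$: if they all vanish, then $g\,d\phi_\ve\in\mathscr W$ has zero periods on all the $\Gamma_l$. Thus, for some real $t_l$ and $s_j$,
$$\mathcal L(g)=\sum_{l=0}^nt_l\int_{\Gamma_l}g\,d\omega+\sum_{j=1}^ns_j\mathsf r_j(g).$$
At $g=ff^*$, both sums are derivatives of the minimum \eqref{min}. For the second, \eqref{pair} gives $\partial\mathsf q/\partial\arg\sigma_j=-2\mathsf r_j(ff^*)$. The first is the derivative at $s=0$ of the minimum with the weights $e^{st_l}$ on $\Gamma_l$. These weights are removed by multiplying the competitors by
$$\exp\Big(\frac s2\Big(t_0+\sum_{l\ge1}(t_l-t_0)A_l\Big)\Big).$$
This moves $\chi$ with velocity $-\Pi(t_l-t_0)_l/4\pi$, rotates the $\sigma_j$ with constant velocities, and multiplies $a$ by a number of modulus $\exp(\frac s2\sum t_l\varpi_l)$. Consequently
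\be\label{der}
0=\frac{d_1-d_1'}{2\kappa d_0}=\upsilon\cdot\nabla_x\log d_0(\ve,x)+2\sum_{l=0}^nt_l\varpi_l,\qquad x\in\mathbb T,
\ee
where $\upsilon$ is a constant vector whose $\chi$-component is $-\Pi(t_l-t_0)_l/4\pi$.

Averaging over $\mathbb T$ gives $\sum t_l\varpi_l=0$. Next, the components of $\nabla_x\log d_0(0,\cdot)$ are linearly independent. Indeed, if $\upsilon\cdot\nabla\log d_0(0,\cdot)=0$, then $\upsilon\cdot\nabla\tau/\tau$ is invariant under translation by $x_1$, by Lemma \ref{theta}. So it is constant, and $\upsilon=0$ by Remark \ref{supp}. The independence persists for small $\ve$. Hence \eqref{der} gives $t_0=\dots=t_n=0$.

In particular $\mathcal L(dA_l/d\phi_\ve)=0$. In the coordinate $\zeta$, the critical point moves with velocity $\partial c_j/\partial\ve_l=-dA_l/d\zeta$. Therefore $\mathcal L(dA_l/d\phi_\ve)=\frac12\partial_{\ve_l}\sum_jV(c_j(\ve))$, and the lemma follows.
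\end{proof}

\subsection{Monodromy.}\label{mono}
By Lemma \ref{bir}, we can use the following classical facts on the hyperplane sections of the image of $X$ in $\mathbb P^n$, $n\ge3$ (see \cite[Chapter III, Section 1]{ACGH}). A general secant is not a trisecant. Any $n$ points of a general section are linearly independent. A general tangent hyperplane has one double intersection, all the others being simple. The monodromy group of the general section is the full symmetric group.

\begin{lemma}\label{id}
One has $\psi(z)=z$.
\end{lemma}
\begin{proof}
Consider the convex open set
$$\mathscr T=\{u\in\mathscr W:\ \Re(u/d\phi)>0\text{ on }\Gamma\}.$$
Regard $u\in\mathscr T$ as a hyperplane. It has no zeros on $\Gamma$. By continuity it has $n$ zeros $p_1,\dots,p_n$ in $\hO$ and $n$ zeros $\iota q_1,\dots,\iota q_n$ in $\iota\hO$. Let $\mathscr T^\circ\subset\mathscr T$ be the set where the zeros are simple and differ from $\infty,\iota\infty$. It is connected, being the complement of an analytic hypersurface. On it, $p_j$ and $\bar q_j$ are locally holomorphic functions of $u$.

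For $u\in\mathscr W_\RE$ near $d\phi$ we have $p_j=q_j=c_j(\ve)$ for some $\ve$. By Lemma \ref{sum} and \eqref{V}, the identity
\be\label{abel}
\sum_j\Big(p_j\bar q_j-\psi(p_j)\overline{\psi(q_j)}+\mathfrak h(p_j)+\overline{\mathfrak h(q_j)}\Big)=\text{const}
\ee
holds for these $u$. It therefore persists under continuation along any path in $\mathscr T^\circ$.

We claim that some $u\in\mathscr T$ has a multiple zero in $\Omega$. Since $\dim\mathscr W\ge4$, vanishing to order four at a general point of $\Gamma$ imposes four independent conditions on $\mathscr W$. By semicontinuity, so does vanishing on $2c+2\iota c$, for $c\in\Omega$ close to that point. Thus the map which sends $\tilde u\in\mathscr W_\RE$ to its $1$-jet at $c$ has real rank four. So we can choose $\tilde u\in\mathscr W_\RE$ such that $d\phi+i\tilde u$ vanishes twice at $c$. This differential lies in $\mathscr T$, which proves the claim.

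After a small perturbation among tangent hyperplanes, the zero is exactly double, and the other zeros are simple and differ from $\infty,\iota\infty$. A small loop in $\mathscr T^\circ$ near this point interchanges two of the $p_j$, say $p_1$ and $p_2$, and fixes all the other zeros. The sum of the terms containing $\mathfrak h$ is unchanged, since the branches of $\mathfrak h$ differ by constants. Subtracting the two determinations of \eqref{abel}, we get, on an open subset of $\mathscr W$,
\be\label{Q}
Q(p_1,p_2)\,\overline{Q(q_1,q_2)}=1,\qquad Q(z,w):=\frac{\psi(z)-\psi(w)}{z-w}.
\ee

It remains to show that $Q$ is constant. Suppose that it is not. Since $Q$ is symmetric, neither $\partial_1Q$ nor $\partial_2Q$ vanishes identically. Let $P_1,\dots,P_4$ denote the points $p_1,p_2,\iota q_1,\iota q_2$. In local coordinates a simple zero moves according to $\dot P=-\dot u(P)/u'(P)$. Differentiating \eqref{Q} thus gives a linear relation $\sum_{i=1}^4s_i\dot u(P_i)=0$, valid for all $\dot u\in\mathscr W$. For general $u$ one has $s_1s_2\ne0$ and
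\be\label{ratio}
\frac{s_1u'(P_1)}{s_2u'(P_2)}=\frac{\partial_1Q}{\partial_2Q}(P_1,P_2).
\ee
If $n\ge4$, this contradicts the independence of the four points.

Let $n=3$. The linear relation among four points of a general plane section is unique up to a factor, and none of its coefficients vanishes. By \eqref{ratio}, the quotient on its left side stays constant when the plane $u$ turns about the line $P_1P_2$. This is an algebraic condition on $(u,P_1,\dots,P_4)$. Since the monodromy group is the full symmetric group, it holds for every choice of four of the six zeros.

Take $P_1,P_2$ general, and let $u$ tend to the plane through $P_2$ which is tangent at $P_1$. This is a general tangent plane, so it has three further simple zeros. At least one of them moves with $P_2$, since otherwise the projection of $X$ from the tangent line would have degree one. Let $P_3$ tend to that zero and $P_4$ to another of the three. In the limit $P_1P_3$ is a general secant, so $P_1,P_3,P_4$ are not collinear and $s_1/s_2$ stays bounded. But $u'(P_1)/u'(P_2)\to0$. So the left side of \eqref{ratio}, a nonzero constant, tends to zero, which is absurd.

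Hence $Q$ is constant, $\psi$ is affine, and $\psi(z)=z$.
\end{proof}

Combining Lemmata \ref{torelli} and \ref{id}, we obtain the main result.

\begin{theorem}\label{main}
Let $K$ be a non-resonant obstacle with $N\ge4$ components, and let $K'$ be a non-degenerate obstacle with at most $N$ components. Let $k>0$ be such that $k^2$ is a Dirichlet eigenvalue of neither $K$ nor $K'$. Then $F_k^K$ and $F_k^{K'}$ have the same eigenvalues if and only if $K$ and $K'$ are congruent.
\end{theorem}

\begin{remark}
The coefficients $d_r$ are real on $\mathbb T$. So the proof uses only the moduli $|\lambda_1|\ge|\lambda_2|\ge\dots$, that is, the denominators of the series in \cite{MP} and \cite{Ki}. It suffices that $|\lambda_j'|/|\lambda_j|=1+O(j^{-J})$ for every $J$.
\end{remark}

\subsection{Applications}
\subsubsection{Obstacles with an unknown number of components.}
\begin{corollary}
Let $K$ and $K'$ be non-resonant obstacles, one of which has at least four components, and let $k^2$ be a Dirichlet eigenvalue of neither. If their Scattering Matrices at the frequency $k$ are unitarily equivalent, then $K$ and $K'$ are congruent.
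\end{corollary}
\begin{proof}
Apply Theorem \ref{main}, taking as $K$ the obstacle with more components.
\end{proof}

\subsubsection{Obstacles with the same scattering phase.}
\begin{corollary}
Let $K$ be non-resonant with at least four components, and let $K'$ be any non-degenerate obstacle. If $\det S_k^K=\det S_k^{K'}$ for $k$ in an open interval, then $K$ and $K'$ are congruent.
\end{corollary}
\begin{proof}
The determinants continue meromorphically to the logarithmic cover of $\CO\backslash\{0\}$, and they agree there. By the Birman--Kre\u\i n formula they determine the heat invariants (see \cite{HZe}). Among these is the total curvature $2\pi N$ of $\Gamma$. So the two obstacles have the same number of components.

Let $\mathsf R$ be the antipodal map. By unitarity and \cite[Proposition 2.1]{CH},
$$S_{e^{i\pi}k}=\mathsf R(2-S_k^{-1})\mathsf R .$$
Fix $k>0$ and write $S_k=1+2F$. By induction, $S_{e^{i\pi l}k}$ is conjugate to $(1+2(l+1)F)(1+2lF)^{-1}$ for $l\ge0$. The inverses exist because the spectrum of $F$ meets $\RE$ only within $\{0,-1\}$. Hence
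$$\det(1+2lF)=\prod_{j=0}^{l-1}\det S_{e^{i\pi j}k}.$$
The entire function $t\mapsto\det(1+2tF)$ has exponential type zero. By Carlson's theorem it is determined by these values. So $F^K_k$ and $F_k^{K'}$ have the same nonzero eigenvalues, for every $k>0$. Now choose $k^2$ outside both Dirichlet spectra. Both operators are then injective, by Lemma \ref{apriori}(1), and Theorem \ref{main} applies.
\end{proof}

\end{document}
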